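\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\as}{\mathrm{a}}
\newcommand{\cin}{\chi_{\mathrm{in}}}
\newcommand{\cout}{\chi_{\mathrm{out}}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\PV}{\operatorname{PV}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
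\newcommand{\ev}[1]{\langle #1\rangle}

\title{Ground state energy of the dilute spin-polarized Fermi gas:\\
Second order in the scattering volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of the dilute spin-polarized Fermi gas in three
dimensions up to and including the term of second order in the $p$-wave scattering volume.
The upper and lower bounds match and confirm a formula predicted by Ding and Zhang
(Phys.\ Rev.\ Lett.\ 123 (2019), 070404). They hold for every non-negative radial interaction
of finite range, hard spheres included. The proof writes the Hamiltonian as a constant plus a
sum of squares, up to a small error, and shows that the squares almost vanish on a Jastrow-type
state.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $N$ fermions, all in the same spin state, move in the box $\Lambda=[-L/2,L/2]^3$ and repel
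each other through a radial potential $v\ge0$ of finite range. The value $+\infty$ is permitted.
With $\hbar=2m=1$ the Hamiltonian is
\[
H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}v(x_i-x_j)
\qquad\text{on }\textstyle\bigwedge^N L^2(\Lambda).
\]
Our subject is the energy density
\[
e(\rho)=\lim_{L\to\infty,\ N/L^3\to\rho}L^{-3}\inf\operatorname{spec}H_N .
\]
The limit exists and does not depend on the boundary conditions \cite{Rob71}. We use periodic ones.

Write $k_F=(6\pi^2\rho)^{1/3}$, and let $a$ and $R_{\rm eff}$ be the $p$-wave scattering length
and effective range of $v$. Ding and Zhang \cite{DZ19} predicted that, as $ak_F\to0$,
\begin{equation}\label{eq.conj}
\frac{e(\rho)}{\rho k_F^2}=\frac35+\frac{2}{5\pi}a^3k_F^3-\frac{1}{35\pi}a^6R_{\rm eff}^{-1}k_F^5
+\frac{2066-312\log2}{10395\pi^2}a^6k_F^6+o(a^6k_F^6).
\end{equation}
See \cite{Kai12} for related diagrammatic calculations. The first term is the energy of the free
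gas, and the next two describe the scattering of two particles in vacuum. The fourth is a
many-body effect: a colliding pair cannot pass through states that are occupied by the Fermi sea.

Lauritsen and Seiringer \cite[Theorem 1.3]{LS24a} proved the first three terms of
\eqref{eq.conj} as an upper bound, with an error $O((ak_F)^{5+1/7}|\log ak_F|^6)$.
In \cite{LS24b}, where \eqref{eq.conj} is stated as a conjecture, they proved the first two terms
as a lower bound. The error there is $O((ak_F)^{3+3/10}|\log ak_F|)$ for integrable $v$, and
$o(a^3k_F^3)$ for hard cores. To our knowledge these are the best bounds so far. In this paper we
prove all of \eqref{eq.conj}. The fourth term is new as an upper bound, and the third and fourth
terms are new as a lower bound.

For fermions of spin $1/2$ the interaction energy is governed by the $s$-wave scattering length.
Its leading order was found in \cite{LSS05}, see also \cite{FGHP21}. The counterpart of the fourth
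term in \eqref{eq.conj} is the Huang--Yang correction, which Giacomelli, Hainzl, Nam and Seiringer
established for square integrable potentials \cite{GHNS26,GHNS25}. A two-dimensional upper bound
is given in \cite{HSS26}. The Huang--Yang correction is smaller than the leading interaction energy
by one power of $k_F$, whereas three powers have to be resolved in \eqref{eq.conj}.

For bosons the corresponding term is the Lee--Huang--Yang correction, see \cite{YY09,FS20,FS23}.
There the upper bound for hard cores was obtained only recently \cite{BBCOS26a,BBCOS26b}.

\subsection{Precise statement of results}

We describe the interaction by the two lengths used in \cite{LS24a}.

\begin{defn}\label{def.a}
The \emph{$p$-wave scattering length} $a$ is given by
\[
12\pi a^3=\min\Big\{\int_{\R^3}|x|^2\big(|\nabla f|^2+\tfrac12vf^2\big)\ud x:\
f(x)\to1\text{ as }|x|\to\infty\Big\},
\]
with the convention $\infty\cdot0=0$. From now on $f$ is the minimizer, called the
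\emph{scattering function}. The length $a_0$ is given by
\[
36\pi a^3a_0^2=\int_{\R^3}|x|^4\big(|\nabla f|^2+\tfrac12vf^2\big)\ud x .
\]
\end{defn}

\noindent
One has $R_{\rm eff}^{-1}=\frac{18}{5}a_0^2a^{-3}$ by \cite[Proposition 1.5]{LS24a}. For a hard
core of radius $R_0$ one has $a=a_0=R_0$. Our result is the following.

\begin{thm}\label{thm.main}
There is a universal constant $\kappa>0$ with the following property. Let
$v:\R^3\to[0,\infty]$ be measurable and radial, with $v(x)=0$ for $|x|>R_0$ and with $a>0$.
If $ak_F$ is sufficiently small, then
\[
e(\rho)=\rho k_F^2\left[\frac35+\frac{2}{5\pi}a^3k_F^3-\frac{18}{175\pi}a^3a_0^2k_F^5
+\frac{2066-312\log2}{10395\pi^2}a^6k_F^6+\mathcal R\right],
\]
where
\[
-C(ak_F)^7\le\mathcal R\le C(ak_F)^{6+\kappa}.
\]
The constant $C$ and the smallness condition depend only on $R_0/a$.
\end{thm}

\noindent
The proof has three steps.
\begin{enumerate}
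\item[(1)] Construct two sums of squares $\cK,\cV\ge0$ and a number $E_*$ such that
$H_N=E_*+\cK+\cV$, up to a small multiple of $\cK$ and a negligible constant. This is
Theorem~\ref{thm.sos}. It holds in every state, so it serves for both bounds.
\item[(2)] Evaluate $E_*$. This is Lemma~\ref{lem.const}, and it completes the lower bound.
\item[(3)] Find a state in which $\cK$ and $\cV$ are small. We multiply a correlated state with
bounded momenta by a Jastrow factor. On such states the Jastrow factor can be controlled uniformly
in the volume by an induction in the particle number (Lemma~\ref{lem.F}). This replaces the
cluster expansion and the box method of \cite{LS24a}.
\end{enumerate}

\begin{remark}[Origin of the methods]
Completing one square in the kinetic energy and one in the potential energy is the strategy of
\cite{GHNS25}, which builds on \cite{CHN24,FS20,Bro25}. A related use of sums of squares in
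perturbation theory appears in \cite{Has22}. As in \cite{Bro25}, our squares involve all incoming
pairs of low momentum. The regularized energy denominator and its Laplace representation are taken
from \cite{GHNS26}. Counting excitations by cutting out a shell around the Fermi surface is done as
in \cite{FGHP21,GHNS25}.

The trial state combines the ans\"atze of \cite{Jas55} and \cite{CK60}. A Jastrow factor times a
correlated state is used for fermions in small boxes in \cite{HSS26}, and for bosons directly in the
thermodynamic limit in \cite{BBCOS26a}. The latter work also uses the pull-through formulas
\eqref{eq.pull} to avoid computing the norm of the state.
\end{remark}

\begin{remark}
We expect the next term of the expansion to be of order $(ak_F)^7$, where $f$-wave scattering
enters. The lower bound reaches this order. The upper bound does not, and we have not tried to
optimize $\kappa$.
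\end{remark}

Section~\ref{sec.prelim} fixes the notation and collects two-body estimates.
Section~\ref{sec.sos} contains the sum-of-squares decomposition and the lower bound, and
Section~\ref{sec.trial} the upper bound. The constant $E_*$ is computed in
Appendix~\ref{app.const}.

\section{Preliminary computations}\label{sec.prelim}

We rescale lengths so that $k_F=1$. Then $\rho=1/(6\pi^2)$, and $a$, $a_0$ become $\eps=ak_F$,
$\eps_0=a_0k_F$. The range of the rescaled potential is at most $R_*\eps$, where we take
$R_*=2R_0/a$. Let
\[
\Lambda^*=\tfrac{2\pi}{L}\Z^3,\qquad B=\{\xi\in\Lambda^*:|\xi|\le1\},\qquad N=\#B,
\]
and let $E_L=\inf\operatorname{spec}H_N$. Then $E_L/L^3\to e(\rho)$.

\begin{notation}
Constants in $\lesssim$ and $O(\cdot)$ depend only on $R_*$, and on the order of a derivative where
one is involved. We take $\eps$ small depending on $R_*$. We take $L$ large depending only on $R_*$
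and on a lower bound for $\eps$; in particular $L\ge\eps^{-10}$.

We write $\ev{x}=(1+|x|^2)^{1/2}$ and $\hat g(\xi)=\int g(x)e^{-i\xi\cdot x}\ud x$. For a function
on $\Lambda^*$ we set $\norm g_2^2=L^{-3}\sum_\xi|g(\xi)|^2$. For an operator $A$ we write
$|A|^2=A^*A$, $2\Re A=A+A^*$ and $\ev A_\Psi=\ev{\Psi,A\Psi}$. The letters $x,y,z$ denote positions
and $\xi,p,q,m,n$ denote momenta. Compactly supported functions of position are identified with
their periodizations.
\end{notation}

It is enough to prove the bounds of Theorem~\ref{thm.main} for $E_L/L^3$ and for \emph{bounded} $v$,
with the uniformity just described. To see this, let $v_j=\min\{v,j\}$, with scattering functions
$f_j$. Along a subsequence, $1-f_j$ converges almost everywhere and weakly in the norm
$\norm{|x|\nabla\cdot}_{L^2}$. Insert any bounded weight $g\ge0$ into the first integral of
Definition~\ref{def.a}. By weak lower semicontinuity and Fatou's lemma, the weighted integral for
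$v$ and the limit function is at most the $\liminf$ of those for $(v_j,f_j)$. The choice $g=1$ shows
that the limit is $f$ and that $a(v_j)\to a$. Using both $g$ and $\norm g_\infty-g$ then shows that
the weighted integrals converge. Since $f_j=1-a(v_j)^3/|x|^3$ beyond the range of $v$, we get
$a_0(v_j)\to a_0$. Finally, at fixed $L$, Rellich's theorem and Fatou's lemma give
$E_L(v_j)\to E_L(v)$. So we may let first $j\to\infty$ and then $L\to\infty$.

From now on $v$ is bounded. No estimate will depend on $\norm v_\infty$.

\subsection{The scattering function}

The function $f$ is the zero energy scattering solution in five dimensions, see
\cite[Appendix A]{LY01} and \cite[Section 2.1]{LS24a}. It is radial and $C^1$, it satisfies
$0<f\le1$ and $(r^4f')'=\frac12r^4vf$, and it equals $1-\eps^3/r^3$ beyond the range of $v$. Put
\[
\omega=1-f,\qquad \mu=vf .
\]

\begin{lemma}\label{lem.scat}
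We have $0\le\omega\le\min\{1,\eps^3|x|^{-3}\}$, $|x||\nabla\omega|\le3\omega$ and
$-2\Delta(x\omega)=x\mu$. Moreover,
\begin{gather}
\int|x|^2\mu=24\pi\eps^3,\qquad
\frac12\int|x|^4\mu+5\int|x|^2\omega^2=36\pi\eps^3\eps_0^2,\label{eq.moments}\\
\int\mu\lesssim\eps,\qquad
\iint\mu(x)\mu(y)\frac{|x||y|}{|x-y|}\ud x\ud y\lesssim\eps^3.\label{eq.newton}
\end{gather}
\end{lemma}

\begin{proof}
The function $r^4f'$ increases from $0$ to $3\eps^3$. This gives the first identity in
\eqref{eq.moments}. Since $\omega(r)=\int_r^\infty f'$, it also gives
$rf'/3\le\omega\le\eps^3r^{-3}$. The equation for $x\omega$ follows from
$\Delta(x\omega)=x\,r^{-4}(r^4\omega')'$.

For the second identity write $vf^2=\mu-\mu\omega$ and integrate by parts twice:
\[
\int_0^\infty r^6\big(\omega'^2-\tfrac12\mu\omega\big)
=\int_0^\infty\big(r^6\omega'^2+r^2\omega(r^4\omega')'\big)=5\int_0^\infty r^4\omega^2 .
\]
With $R=R_*\eps$ we have $\int\mu=8\pi\big(R^2f'(R)+2\int_0^Rrf'\big)\le40\pi R$. Finally, Newton's
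theorem gives $\int\mu(y)|y||x-y|^{-1}\ud y\le\int\mu$, which implies the last bound.
\end{proof}

Fix a smooth radial $\vartheta:\R^3\to[0,1]$ that equals $1$ for $|x|\le\frac12$ and $0$ for
$|x|\ge1$. Define
\[
w=\vartheta\omega,\qquad \varrho(x)=\min\{1,\eps^3|x|^{-3}\}\one_{|x|\le1}.
\]
Then $1-w=f$ on the support of $v$, and
\begin{equation}\label{eq.w}
w+|x||\nabla w|\lesssim\varrho,\quad |x|\varrho\le\eps,\quad
\int\varrho\lesssim\eps^3|\log\eps|,\quad\int\varrho^2\lesssim\eps^3,\quad
\int|x|^2\varrho^2\lesssim\eps^5 .
\end{equation}

\subsection{Second quantization}

Let $a_\xi$ annihilate the plane wave $L^{-3/2}e^{i\xi\cdot x}$. Fix a smooth radial
$\chi:\R^3\to[0,1]$ that equals $1$ for $|\xi|\le2$ and $0$ for $|\xi|\ge3$. Set
\[
a_x=L^{-3/2}\sum_\xi e^{i\xi\cdot x}a_\xi,\qquad
\alpha_x=L^{-3/2}\sum_\xi\chi(\xi)e^{i\xi\cdot x}a_\xi .
\]
Recall that $a(g)=\int\bar g(x)a_x\ud x$ has norm $\norm g_{L^2}$. Thus $\alpha_x$ and its
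derivatives are bounded uniformly in $L$.

Let $\psi_F$ be the normalized Slater determinant with momenta in $B$. Put $d_\xi=a_\xi$ for
$\xi\notin B$ and $d_\xi=a_\xi^*$ for $\xi\in B$, so that $d_\xi\psi_F=0$. On $N$-particle states,
\[
\sum_i-\Delta_{x_i}=E_F+\sum_\xi e_\xi d_\xi^*d_\xi,\qquad
E_F=\sum_{\xi\in B}\xi^2,\qquad e_\xi=|\xi^2-1| .
\]
We shall use the lattice point bound
\begin{equation}\label{eq.count}
\#\{\xi\in\Lambda^*:e_\xi\le\delta\}\lesssim(\delta+L^{-1})L^3,\qquad 0\le\delta\lesssim1 .
\end{equation}

A \emph{kernel} is a function $W(p,q,m,n)$ on the set $p+q=m+n$. On this set we write
\[
P=\frac{m+n}2,\qquad r=\frac{p-q}2,\qquad k=\frac{m-n}2,\qquad
D=p^2+q^2-m^2-n^2=2(r^2-k^2),
\]
and $\cin=\chi(m)\chi(n)$, $\cout=\chi(p)\chi(q)$. We denote by $W^+$ the kernel $W$ multiplied by
the indicator function of $\{|p|,|q|>1\ge|m|,|n|\}$. On that set $D=e_p+e_q+e_m+e_n$.

To a kernel we associate an operator $[W]$ and a family $(W_\xi)_{\xi\in\Lambda^*}$:
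\begin{gather*}
[W]=\frac1{4L^3}\sum_{p,q,m,n}W\,a_p^*a_q^*a_na_m,\\
W_p=\frac1{2L^3}\sum_{q,m,n}W\,a_q^*a_na_m\quad(p\notin B),\qquad
W_m=-\frac1{2L^3}\sum_{p,q,n}W\,a_p^*a_q^*a_n\quad(m\in B).
\end{gather*}
All sums are restricted to $p+q=m+n$. We call $W$ \emph{antisymmetric} if it is odd under
$p\leftrightarrow q$ and under $m\leftrightarrow n$. In that case $W_\xi=d_\xi[W]-[W]d_\xi$. By
momentum conservation $[W]\psi_F-[W^+]\psi_F$ is a multiple of $\psi_F$. Hence, for antisymmetric
$W$,
\begin{equation}\label{eq.vac}
\ev{[W]}_{\psi_F}=\frac1{2L^3}\sum_{m,n\in B}W(m,n,m,n),\qquad
\sum_\xi e_\xi\norm{W_\xi\psi_F}^2=\frac1{4L^6}\sum_{p,q,m,n}D\,|W^+|^2 .
\end{equation}
For an even function $g$ we have $\frac12\iint g(x-y)a_x^*a_y^*a_ya_x=[g^\as]$, where
\begin{equation}\label{eq.ga}
g^\as(r,k)=2\int g(x)\sin(r\cdot x)\sin(k\cdot x)\ud x
=-\int_{-1}^1k\cdot\nabla\hat g(r+sk)\ud s .
\end{equation}

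\subsection{The correlation kernels}

Fix a smooth radial $\theta:\R^3\to[0,1]$ that equals $0$ for $|r|\le10$ and $1$ for $|r|\ge11$. We
define three antisymmetric kernels,
\begin{equation}\label{eq.kernels}
\eta=\frac{\theta(r)\mu^\as\cin}{D},\qquad
t=\Big(\frac{(1-\theta(r))\mu^\as}{D+\eps^5}\Big)^+,\qquad
\varphi=w^\as\cin .
\end{equation}
The first two enter the squares, and the third is the linearization of the Jastrow factor. On the
support of $\eta$ we have $|p|,|q|\ge7$, and on that of $t$ we have $|p|,|q|\le14$. Let
\[
h(q)=\eps^3\ev q^{-1}\ev{\eps q}^{-2},\qquad\text{so that}\qquad
\norm h_2+\norm h_\infty\lesssim\eps^{5/2}.
\]

\begin{lemma}\label{lem.kernels}
The following bounds hold, and each of them also holds for all derivatives of the function inside
the absolute value:
\begin{gather*}
|\mu^\as-16\pi\eps^3\,r\cdot k|\lesssim\eps^5\quad(|r|,|k|\le11),\qquad
|\mu^\as|\lesssim\ev r^2h(r)\quad(|k|\le3),\\
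|\eta|\lesssim h(q),\qquad|\eta-\varphi|\lesssim\eps^3\ev q^{-3}.
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows by expanding the sines in \eqref{eq.ga} and using \eqref{eq.moments}.

Since $\mu$ is radial, $\hat\mu(\xi)=\int\mu(x)j(|x|\xi)\ud x$ with $j(\xi)=\sin|\xi|/|\xi|$. Every
derivative of $j$ is $O(\ev\xi^{-1})$, and $\nabla j(0)=0$. By Lemma~\ref{lem.scat},
\[
|\partial^\beta\hat\mu(\xi)|\lesssim\min\{\eps^3\ev\xi,\eps/|\xi|\}\quad(|\beta|\ge1),\qquad
|\partial^\beta\hat\mu(\xi)|\lesssim\eps^3\quad(|\beta|\ge2).
\]
With \eqref{eq.ga} this gives the second bound. The third follows, because $\ev q$ and $\ev r$ are
comparable on the support of $\cin$.

For $|r|\le11$ both $\eta$ and $\varphi$ are $O(\eps^3)$, since $\int|x|^2w\lesssim\eps^3$. Now let
$|r|>11$. We have $xw=x\omega-\eps^3(1-\vartheta)x/|x|^3$, so the equation for $x\omega$ gives
$\nabla\hat w(\xi)=\nabla\hat\mu(\xi)/(2\xi^2)+\eps^3\psi(\xi)$. Here $\psi$ is a fixed function that
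is smooth away from $0$ and decays rapidly with all derivatives. Therefore
\[
\frac{\mu^\as}{D}-w^\as=-\frac12\int_{-1}^1k\cdot\nabla\hat\mu(r+sk)
\Big(\frac1{r^2-k^2}-\frac1{|r+sk|^2}\Big)\ud s+O(\eps^3|r|^{-3}).
\]
The parenthesis equals $2s\,r\cdot k/|r|^4+O(|r|^{-4})$, and
$\nabla\hat\mu(r+sk)=\nabla\hat\mu(r)+O(\eps^3)$. The product of the two leading terms is odd in $s$
and integrates to zero. The other products are $O(\eps^3|r|^{-3})$. All these remainder estimates
remain valid after differentiation in $r$ and $k$.
\end{proof}

\section{Sum-of-squares decomposition}\label{sec.sos}

Put $X=\eta+t$ and define
\begin{gather*}
\cK=\sum_\xi e_\xi\,|d_\xi+X_\xi|^2,\qquad
\cV=\frac12\iint v(x-y)\,|a_ya_x-f(x-y)\alpha_y\alpha_x|^2\ud x\ud y,\\
E_*=\ev{H_N-\cK-\cV}_{\psi_F}.
\end{gather*}
Both $\cK$ and $\cV$ are non-negative quadratic forms on the $N$-particle functions in $H^1$.

\begin{thm}\label{thm.sos}
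For every normalized $N$-particle state $\Psi\in H^1$,
\[
\big|\ev{H_N-\cK-\cV}_\Psi-E_*\big|\lesssim\eps^{1/5}\big(\ev\cK_\Psi+\eps^7L^3\big).
\]
\end{thm}

\begin{lemma}\label{lem.const}
The constant $E_*$ satisfies
\[
\frac{E_*}{L^3}=\frac1{6\pi^2}\left[\frac35+\frac2{5\pi}\eps^3-\frac{18}{175\pi}\eps^3\eps_0^2
+\frac{2066-312\log2}{10395\pi^2}\eps^6+O(\eps^7)\right].
\]
\end{lemma}

\noindent
Lemma~\ref{lem.const} is proved in Appendix~\ref{app.const}. For small $\eps$,
Theorem~\ref{thm.sos} gives $E_L\ge E_*-\eps^7L^3$. \emph{The lower bound in Theorem~\ref{thm.main}
follows.}

The rest of this section proves Theorem~\ref{thm.sos}. We fix $\Psi$ and write
\begin{equation}\label{eq.Qnu}
Q=\eps^7+L^{-3}\ev\cK_\Psi,\qquad \nu=L^{-3}\sum_\xi\norm{d_\xi\Psi}^2 .
\end{equation}
There are at most $2N$ excitations, so $\nu\lesssim1$.

\subsection{Kernels of product form}

A \emph{product} is a kernel $E=g_1(p)g_2(q)g_3(m)g_4(n)$. Its four \emph{fields} are
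\[
o_j(x)=L^{-3/2}\sum_\xi g_j(\xi)e^{-i\xi\cdot x}a_\xi^*\quad(j=1,2),\qquad
o_j(x)=L^{-3/2}\sum_\xi g_j(\xi)e^{i\xi\cdot x}a_\xi\quad(j=3,4).
\]
We have $\norm{o_j(x)}=\norm{g_j}_2$ and $[E]=\frac14\int o_1o_2o_4o_3\ud x$, and
\begin{equation}\label{eq.fields}
E_p=\frac{g_1(p)}{2L^{3/2}}\int e^{-ip\cdot x}o_2o_4o_3\ud x,\qquad
E_m=-\frac{g_3(m)}{2L^{3/2}}\int e^{im\cdot x}o_1o_2o_4\ud x .
\end{equation}
A field, or the adjoint of one, is an \emph{annihilator} if it is a linear combination of the
$d_\xi$. For an annihilator $o$ with symbol $g$, Plancherel's theorem gives
\begin{equation}\label{eq.ann}
\int\norm{o(x)\Psi}^2\ud x=\sum_\xi|g(\xi)|^2\norm{d_\xi\Psi}^2\le\norm g_\infty^2\,\nu L^3 .
\end{equation}

\begin{defn}
A product has \emph{size} $s$ if $|g_1|\le1$ and $|g_3|,|g_4|\le\one_{|\cdot|\le3}$, and one of the
following holds:
\begin{enumerate}
\item[(i)] $\norm{g_2}_2+\norm{g_2}_\infty\le s$;
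\item[(ii)] $g_1,g_2$ vanish on $B$, $g_3,g_4$ vanish outside $B$, $|g_2|\le1$, and
$\norm{g_j}_2^2\le s$ for $j=2,3,4$.
\end{enumerate}
A kernel has size $s$ if it is a sum or integral of terms $c_iE_i$, where the $E_i$ are products of
size $s_i$ and the sum or integral of $|c_i|s_i$ is at most $s$.
\end{defn}

\noindent
Multiplication by a product of functions bounded by $1$ preserves the size. We also record that a
product of size $s$ satisfies
\begin{equation}\label{eq.size}
\prod_{j\in J}\norm{g_j}_\infty\prod_{j\notin J}\norm{g_j}_2\lesssim s
\qquad\text{whenever }1\in J\subset\{1,2,3,4\},\ \#J\le2 .
\end{equation}

Smooth kernels are sums of products. Suppose that $W$ vanishes unless $|m|,|n|\le M$. Suppose also
that, in the coordinates $(q,m,n)$, its derivatives in $(m,n)$ of order at most $8$ are bounded by
$g(q)$. A Fourier series in $(m,n)$ then gives
\begin{equation}\label{eq.fourier}
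W=\sum_{\tau\in\Z^6}g_{2,\tau}(q)g_{3,\tau}(m)g_{4,\tau}(n),\qquad
|g_{2,\tau}|\le C_M\ev\tau^{-8}g,\qquad|g_{3,\tau}|=|g_{4,\tau}|=\one_{|\cdot|\le M}.
\end{equation}
We apply this to $\eta$ and to $(1-\theta)\mu^\as\cin$. For $t$ we also write
\[
\frac1{D+\eps^5}=\int_0^\infty e^{-\sigma\eps^5}e^{-\sigma(e_p+e_q+e_m+e_n)}\ud\sigma .
\]
By \eqref{eq.count}, $L^{-3}\sum_{|\xi|\le14}e^{-2\sigma e_\xi}\lesssim(1+\sigma)^{-1}+L^{-1}$, so
the resulting products are of type (ii). We obtain
\begin{equation}\label{eq.sizes}
\eta\text{ has size }O(\eps^{5/2}),\qquad t\text{ has size }O(\eps^3|\log\eps|).
\end{equation}

The next lemma compares expectations in $\Psi$ with those in $\psi_F$.

\begin{lemma}\label{lem.replace}
Let $W,W'$ have sizes $s,s'$, let $|\lambda(\xi)|\le1$, and put
$\cB_\Psi=L^{-3}\sum_\xi\lambda(\xi)\ev{W_\xi\Psi,W'_\xi\Psi}$. Then
\[
|\cB_\Psi|\lesssim ss',\qquad|\cB_\Psi-\cB_{\psi_F}|\lesssim ss'\nu^{1/2}.
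\]
If $\lambda$ is supported in $B$, and $W,W'$ vanish unless $|p|,|q|>3$, then
$|\cB_\Psi-\cB_{\psi_F}|\lesssim ss'\nu$.
\end{lemma}

\begin{proof}
We may assume that $W=E$ and $W'=E'$ are products, and that $\lambda$ is supported either outside
$B$ or in $B$. The \emph{outer} index is $1$ in the first case and $3$ in the second. Let $A(x)$ and
$A'(y)$ be the corresponding products of three fields in \eqref{eq.fields}. Then
$\sum_\xi\lambda E_\xi^*E'_\xi=\iint\gamma(x-y)A(x)^*A'(y)$, where $\hat\gamma$ is, up to
reflection, $\lambda/4$ times the two outer symbols (the first one conjugated).

Anticommute all factors of $A(x)^*$ to the right of those of $A'(y)$. This gives a sum, over partial
pairings $\pi$ of the factors of $A^*$ with those of $A'$, of terms
\begin{equation}\label{eq.pairing}
\pm\iint\Gamma_\pi(x-y)A'_\pi(y)A_\pi(x)^*\ud x\ud y .
\end{equation}
Here $A_\pi,A_\pi'$ consist of the unpaired fields, and $\Gamma_\pi$ is $\gamma$ times the
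anticommutators of the paired ones. Let $I$ consist of the outer index and the paired indices of $E$,
and define $I'$ likewise. The function $\hat\Gamma_\pi$ is a convolution with $\#I-1$ free momenta.
By the Cauchy--Schwarz inequality, for any $j_0\in I$ and $j_0'\in I'$,
\begin{equation}\label{eq.Gamma}
\norm{\hat\Gamma_\pi}_\infty\le
\norm{g_{j_0}}_\infty\prod_{j\in I\setminus\{j_0\}}\norm{g_j}_2\cdot
\norm{g'_{j_0'}}_\infty\prod_{j\in I'\setminus\{j_0'\}}\norm{g'_j}_2 .
\end{equation}
If all fields are paired, \eqref{eq.pairing} is a number. It is $O(ss'L^3)$ by \eqref{eq.size}, with
$j_0=j_0'=1$. Otherwise its expectation is bounded by
\begin{equation}\label{eq.CS}
\norm{\hat\Gamma_\pi}_\infty\Big(\int\norm{A_\pi(x)^*\Psi}^2\ud x\Big)^{1/2}
\Big(\int\norm{A'_\pi(y)^*\Psi}^2\ud y\Big)^{1/2}.
\end{equation}

\emph{Case 1: $E=E^+$ and $E'=E'^+$.} All factors of $A_\pi^*$ are annihilators. If $o_1$ is among
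the unpaired fields, let $o_1^*$ act first on $\Psi$. If not, take $j_0=1$ and let any factor act
first. Apply \eqref{eq.ann} to this factor and bound the others in norm. Do the same for $E'$. By
\eqref{eq.size}, \eqref{eq.CS} is $O(ss'\nu L^3)$. Hence $|\cB_{\psi_F}|\lesssim ss'$ and
$|\cB_\Psi-\cB_{\psi_F}|\lesssim ss'\nu$.

\emph{Case 2: the situation of the last statement.} We may take $g_1,g_2,g_1',g_2'$ supported in
$|\xi|>3$. The three factors of $A^*$ then anticommute, and $o_1^*,o_2^*$ are annihilators. They can
be paired only with $o_1',o_2'$, and vice versa. If one of them is unpaired, the argument of Case~1
applies, with $o_1^*$ or $o_2^*$ acting first. If both are paired, \eqref{eq.pairing} is a number or
has the form $\sum_n\sigma(n)a_na_n^*$ with $|\sigma|\lesssim ss'$. Its expectations in $\Psi$ and
$\psi_F$ then differ by $O(ss'\nu L^3)$. This proves the last statement.

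\emph{General case.} By Case~1 and the Cauchy--Schwarz inequality it suffices to show
\begin{equation}\label{eq.rest}
\sum_\xi\norm{(E-E^+)_\xi\Psi}^2\lesssim s^2\nu L^3 .
\end{equation}
Only type (i) needs attention. Split each $g_j$ into its parts in $B$ and outside $B$, and split
$g_1$ further at $|p|=9$. Consider one of the resulting products that contributes to $E-E^+$.

Suppose first that $\xi\in B$ and $|p|>9$. Then $|q|>3$ by momentum conservation, so $n\notin B$.
The operator therefore vanishes on $\psi_F$, and Case~2 gives \eqref{eq.rest}.

In all other situations the fields in $A$ are bounded, $o_2$ by $s$ and the other two by a constant.
At least one of them is an annihilator. Move it to the right and apply Plancherel's theorem and
\eqref{eq.ann}. An anticommutator produced on the way leaves a single field. By \eqref{eq.fields}, it
contributes to $E_\xi$ a term $\sigma(\xi)d_\xi$ with $|\sigma|\lesssim s$. This also satisfies
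\eqref{eq.rest}.
\end{proof}

\subsection{Bounds on the excitations}

\begin{lemma}\label{lem.apriori}
We have
\begin{equation}\label{eq.apriori}
L^{-3}\sum_\xi\min\{e_\xi,1\}\norm{d_\xi\Psi}^2\lesssim\eps^{-2}Q,\qquad\nu\lesssim Q^{1/2}.
\end{equation}
If $o,o'$ are annihilators with symbols bounded by $\one_{|\cdot|\le14}$, then
\begin{equation}\label{eq.two}
L^{-3}\int\norm{o(x)o'(x)\Psi}^2\ud x\lesssim Q^{5/7}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.replace} and \eqref{eq.sizes}, $\sum_\xi\norm{X_\xi\Psi}^2\lesssim\eps^5L^3$.
Writing $d_\xi=(d_\xi+X_\xi)-X_\xi$, we get the first bound, and also
\[
L^{-3}\sum_{e_\xi>\delta}\norm{d_\xi\Psi}^2\lesssim Q/\delta+\eps^5 .
\]
The other two bounds are trivial if $Q\ge1$, so let $Q<1$. Note that $\eps^5\le Q^{5/7}$. By
\eqref{eq.count}, $\nu\lesssim\delta+Q/\delta+\eps^5$ for $L^{-1}\le\delta\le1$, and we take
$\delta=Q^{1/2}$.

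For \eqref{eq.two} split $o$ at $e_\xi=\delta$. The part with $e_\xi\le\delta$ has norm
$O(\delta^{1/2})$, and the other part can be anticommuted to the right. The left side is thus
$O(\delta\nu+Q/\delta+\eps^5)$. Take $\delta=Q^{1/4}$.
\end{proof}

\begin{lemma}\label{lem.wick}
Let $W$ be a real antisymmetric kernel with $W(p,q,m,n)=W(m,n,p,q)$. Suppose that $W$ vanishes unless
all momenta have length at most $14$, and that its derivatives of order at most $8$ are bounded by
$s$. Put $\sigma_W(\xi)=L^{-3}\sum_{n\in B}W(\xi,n,\xi,n)$. Then
\[
\ev{[W]}_\Psi-\ev{[W]}_{\psi_F}=2\Re\ev{[W^+]}_\Psi
+\sum_\xi\sigma_W(\xi)\ev{a_\xi^*a_\xi-\one_B(\xi)}_\Psi+O(sQ^{17/28}L^3),
\]
and $|\ev{[W^+]}_\Psi|\lesssim sQ^{5/14}L^3$.
\end{lemma}

\begin{proof}
Normal order $[W]$ with respect to the $d_\xi$. The constant term is $\ev{[W]}_{\psi_F}$, the
quadratic term is the sum involving $\sigma_W$, and the terms $d^*d^*d^*d^*$ and $dddd$ give
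$2\Re[W^+]$. In the quartic terms we expand $W$ by \eqref{eq.fourier} with $M=14$, and insert
$g_1=\one_{|\cdot|\le14}$. In each remaining quartic term, at least two annihilators act on one copy
of $\Psi$ and at least one acts on the other. Lemma~\ref{lem.apriori} bounds it by
$CsQ^{5/14}Q^{1/4}L^3$. For $[W^+]$ use \eqref{eq.two} alone.
\end{proof}

\subsection{Expanding the squares (proof of Theorem \ref{thm.sos})}

Expanding $\cV$ gives
\begin{equation}\label{eq.HV}
H_N-\cV=E_F+\sum_\xi e_\xi d_\xi^*d_\xi+2\Re[\mu^\as\cin]-[\cout(\mu f)^\as\cin].
\end{equation}
For the cross terms in $\cK$, antisymmetry gives
\begin{align*}
\sum_\xi e_\xi d_\xi^*\eta_\xi&=\big[\big(e_p+e_q+(1-m^2)_++(1-n^2)_+\big)\eta\big]
=[\theta(r)\mu^\as\cin]+2[(m^2-1)_+\eta],\\
\sum_\xi e_\xi d_\xi^*t_\xi&=[Dt]=\big[((1-\theta(r))\mu^\as)^+\big]-\eps^5[t].
\end{align*}
Next, use $a_qa_{q'}^*=\delta_{qq'}-a_{q'}^*a_q$ to write
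$\sum_{p\notin B}e_p|\eta_p|^2=[G]-\mathcal T$. Here $\mathcal T$ is the resulting three-body
operator, and
\[
G(p,q,m,n)=\frac1{2L^3}\sum_{q'\in\Lambda^*}(e_{p'}+e_{q'})\,\eta(p',q',p,q)\,\eta(p',q',m,n),
\qquad p'=m+n-q'.
\]
Define
\begin{align*}
W_0&=\big((1-\theta(r))\cin+(1-\theta(k))\cout-\cout\cin\big)\mu^\as,\\
W_1&=\cout(\mu\omega)^\as\cin-G .
\end{align*}
For $m,n\in B$ we have $\cin=1$ and $\theta(k)=0$, so $W_0^+=((1-\theta(r))\mu^\as)^+$. Collecting
terms, we arrive at the identity
\begin{equation}\label{eq.identity}
\begin{aligned}
H_N-\cK-\cV={}&E_F+\big([W_0]-2\Re[W_0^+]\big)+[W_1]+2\eps^5\Re[t]-4\Re[(m^2-1)_+\eta]\\
&+\mathcal T-\sum_{m\in B}e_m|\eta_m|^2-\sum_\xi e_\xi\big(2\Re\eta_\xi^*t_\xi+|t_\xi|^2\big).
\end{aligned}
\end{equation}
The two parts of $W_1$ are each of order $\eps^3$, but they cancel by the scattering equation.

\begin{lemma}\label{lem.W1}
The kernel $W_1$ and all its derivatives are $O(\eps^5)$.
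\end{lemma}

\begin{proof}
Every estimate in this proof also holds after differentiation in $P,r,k$. By
Lemma~\ref{lem.kernels}, the summand in $G$ and its gradient in $q'$ are $O(\ev{q'}^2h(q')^2)$.
Replacing the sum by an integral thus costs $O(\eps^3/L)$, and gives
\[
\frac{\cout\cin}{4(2\pi)^3}\int\frac{\theta(r')^2(r'^2+P^2-1)}{(r'^2-r^2)(r'^2-k^2)}\,
\mu^\as(r',r)\mu^\as(r',k)\ud r' .
\]
Here $|P|,|r|,|k|\le3$. The fraction equals $|r'|^{-2}+O(|r'|^{-2}\ev{r'}^{-2})$, and the remainder
contributes $O(\eps^5)$ by Lemma~\ref{lem.kernels}. By Plancherel's theorem the main term is
$\cout\cin$ times
\[
\big\langle\mu\sin(r\cdot x),(-\Delta)^{-1}\mu\sin(k\cdot x)\big\rangle_{L^2(\R^3)} .
\]
By \eqref{eq.newton} we may replace the sines by their arguments, with an error $O(\eps^5)$. Since
$(-\Delta)^{-1}(x\mu)=2x\omega$, the result is
$2\int\mu\omega\,(r\cdot x)(k\cdot x)=(\mu\omega)^\as+O(\eps^5)$.
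\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sos}]
For each operator on the right of \eqref{eq.identity} we bound the difference of its expectations in
$\Psi$ and $\psi_F$, divided by $L^3$.

\emph{The terms with $W_0$.} Apply Lemma~\ref{lem.wick} with $s=C\eps^3$. The term $2\Re[W_0^+]$
cancels. Since $W_0$ is rotation invariant, $\sigma_{W_0}(\xi)=\sigma(|\xi|)+O(\eps^3/L)$ for a
function with $|\sigma|+|\sigma'|\lesssim\eps^3$. On $N$-particle states
$\sum_\xi(a_\xi^*a_\xi-\one_B(\xi))=0$, so we may subtract $\sigma(1)$. Now
$|\sigma(|\xi|)-\sigma(1)|\lesssim\eps^3\min\{e_\xi,1\}$. By \eqref{eq.apriori} the total is
$O(\eps Q+\eps^3Q^{17/28})$.

\emph{The term $[W_1]$.} By Lemmas~\ref{lem.wick} and~\ref{lem.W1} it contributes
$O(\eps^5(Q^{5/14}+Q^{1/2}+Q^{17/28}))$.

\emph{The term $\eps^5[t]$.} In the expansion of $t$ into products we may restrict $g_1$ to
$|p|\le14$, so all fields are bounded. The contribution is $O(\eps^8|\log\eps|)$.

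\emph{The term $[(m^2-1)_+\eta]$.} Its expectation in $\psi_F$ is zero. Expand $\eta$ by
\eqref{eq.fourier}, insert $g_1=\one_{|\cdot|\ge7}$, and include $(m^2-1)_+$ in $g_3$. Then $o_1^*$
and $o_3$ are annihilators whose squared symbols are $O(\min\{e_\xi,1\})$. Bounding $o_2$ and $o_4$
in norm and using \eqref{eq.apriori}, we get $O(\eps^{5/2}\eps^{-2}Q)$.

\emph{The term $\mathcal T$.} Expand $e_p^{1/2}\eta$ by \eqref{eq.fourier}, with $g_1=1$ and
$g(q)=C\ev qh(q)\one_{|q|\ge7}\lesssim\eps^3$. By Plancherel's theorem,
\[
\ev{\mathcal T}_\Psi=\frac14\sum_{\tau,\tau'}\int
\big\langle(o_2')^*o_4o_3\Psi,\ o_2^*o_4'o_3'\Psi\big\rangle\ud x ,
\]
where the primed fields belong to $\tau'$. The annihilators $o_2^*$ and $(o_2')^*$ anticommute with
the other fields. By \eqref{eq.ann} the contribution is $O(\eps^6\nu)=O(\eps^6Q^{1/2})$.

\emph{The last two sums.} The final statement of Lemma~\ref{lem.replace} bounds the contribution of
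the first one by $C\eps^5Q^{1/2}$. In the second one only $|\xi|\le14$ occurs. By
Lemma~\ref{lem.replace} and \eqref{eq.sizes} it contributes $O(\eps^{11/2}|\log\eps|Q^{1/4})$.

Since $Q\ge\eps^7$, we have $Q^b\le\eps^{-7(1-b)}Q$ for $0\le b\le1$. In particular
\[
\eps^3Q^{17/28}\le\eps^{1/4}Q,\qquad\eps^5Q^{5/14}\le\eps^{1/2}Q,\qquad
\eps^{11/2}Q^{1/4}\le\eps^{1/4}Q .
\]
The remaining terms are $O(\eps^{1/2}Q)$. So the sum of all contributions is $O(\eps^{1/5}Q)$.
\end{proof}

\section{Energy of the trial state}\label{sec.trial}

Let $K$ be a parameter with $|\log\eps|\le K\le\eps^{-1/2}$. In this section $A\preceq A'$ means
$A\lesssim K^MA'$ for a universal exponent $M$.

Choose smooth $\zeta_>,\zeta_<:\R^3\to[0,1]$ whose derivatives of order $j$ are $O(K^j)$, as follows.
The function $\zeta_<$ equals $1$ for $|\xi|\le1-2/K$ and vanishes for $|\xi|\ge1-1/K$. The function
$\zeta_>$ equals $1$ for $1+2/K\le|\xi|\le K/4$ and vanishes unless $1+1/K\le|\xi|\le K/2$. Define
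\[
t'=(X-\varphi)\,\zeta_>(p)\zeta_>(q)\zeta_<(m)\zeta_<(n).
\]
This kernel is smooth and antisymmetric, and $t'=t'^+$. Since $D\ge1/K$ on its support, its
derivatives of any fixed order are $\preceq\eps^3$.

Let $F$ be the operator on Fock space that multiplies by $\prod_{i<j}(1-w(x_i-x_j))$. This function
is strictly positive. The trial state is
\begin{equation}\label{eq.trial}
\Psi=F\Phi,\qquad\Phi=c\,e^{-[t']}\psi_F,
\end{equation}
with $c>0$ chosen so that $\norm\Psi=1$. It has exactly $N$ particles. We shall need no information
on $c$.

\begin{lemma}\label{lem.trial}
The state \eqref{eq.trial} satisfies
\[
\ev\cV_\Psi+\sum_\xi e_\xi\norm{(d_\xi+\varphi_\xi+t'_\xi)\Psi}^2\preceq\eps^8L^3 .
\]
\end{lemma}

\noindent
We prove the lemma in Section~\ref{sec.squares}. First we use it to finish the proof of the main
theorem.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm.main}]
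Let $Q$ and $\nu$ be given by \eqref{eq.Qnu} for the trial state, and put $Z=X-\varphi-t'$. By
Lemma~\ref{lem.trial},
\[
Q\lesssim\eps^7+K^M\eps^8+L^{-3}\sum_\xi e_\xi\norm{Z_\xi\Psi}^2 .
\]
By Lemma~\ref{lem.kernels}, $\ev p(\eta-\varphi)$ and its derivatives are $O(\eps^3\ev q^{-2})$,
which is square integrable. By \eqref{eq.fourier} and \eqref{eq.sizes}, both $Z$ and $\ev pZ$
therefore have size $O(\eps^3|\log\eps|)$, uniformly in $K$. Apply Lemma~\ref{lem.replace} to $Z$ for
$\xi\in B$ and to $\ev pZ$ for $\xi\notin B$. With \eqref{eq.vac} and \eqref{eq.apriori} this gives
\begin{equation}\label{eq.Z}
L^{-3}\sum_\xi e_\xi\norm{Z_\xi\Psi}^2\le\frac1{4L^9}\sum_{p,q,m,n}D|Z^+|^2
+C\eps^6|\log\eps|^2Q^{1/4}.
\end{equation}
The last term is at most $C\eps^{3/4}|\log\eps|^2Q$ and can be absorbed. In the sum we have
\[
D|Z^+|^2\lesssim\eps^6\Big(\ev q^{-4}+\frac{\one_{|q|\le14}}{D+\eps^5}\Big).
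\]
Moreover, $Z^+$ vanishes unless $|q|\ge K/4-6$ or one of the four momenta lies within $2/K$ of the
unit sphere. For large $L$ we may replace the sum of this majorant by an integral. The region of
large $q$ gives $O(\eps^6/K)$. In the other regions take as variables the momentum near the sphere
and two further momenta $\xi,\xi'$. We have $D\ge e_\xi+e_{\xi'}$, and $(e_\xi+e_{\xi'})^{-1}$ is
locally integrable. So these regions give $O(\eps^6/K)$ as well.

We conclude that $Q\lesssim\eps^6/K+K^M\eps^8$. Theorem~\ref{thm.sos} and Lemma~\ref{lem.trial} now
give
\[
E_L\le\ev{H_N}_\Psi\le E_*+C\big(\eps^6/K+K^M\eps^8\big)L^3 .
\]
Take $K=\eps^{-\kappa}$ with $\kappa=\min\{\frac12,\frac2{M+1}\}$ and apply Lemma~\ref{lem.const}.
\end{proof}

\subsection{The Jastrow factor on states of bounded momentum}

Define the multiplication operators
\[
F_x=\prod_j(1-w(x-x_j)),\qquad R_x=F_x-1+\sum_jw(x-x_j).
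\]
Since $a_x$ sets one variable equal to $x$, we have
\begin{equation}\label{eq.pull}
a_xF=F_xFa_x,\qquad Fa_x^*=a_x^*F_xF,\qquad a_yF_x=(1-w(x-y))F_xa_y .
\end{equation}
With $w_j=w(x-x_j)$ we also have $0\le F_x\le1$ and
\begin{equation}\label{eq.bonf}
1-F_x\le\sum_jw_j,\qquad 0\le R_x\le\sum_{i<j}w_iw_j,\qquad
|\nabla_xR_x|\le\sum_{i\ne j}|\nabla w_i|\,w_j .
\end{equation}
For a family of vectors $\Theta_y$, the relation $a_ya_z^*=\delta(y-z)-a_z^*a_y$ and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eq.create}
\Big\lVert\int g(y)a_y^*\Theta_y\ud y\Big\rVert^2\le\int|g(y)|^2\norm{\Theta_y}^2\ud y
+\iint|g(y)||g(z)|\,\norm{a_z\Theta_y}^2\ud y\ud z .
\end{equation}

Let $\cF_K$ be the Fock space over the modes $|\xi|\le K$, equipped with the norm
$\norm{\Phi'}_F=\norm{F\Phi'}$. It is finite dimensional, it is invariant under $a_x$, and it
contains $\Phi$. The main point of the next lemma is that $a_x$ is bounded in this norm, uniformly
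in $L$.

\begin{lemma}\label{lem.F}
Let $\Phi'\in\cF_K$ with $\norm{\Phi'}_F\le1$. Then, uniformly in the positions:
\begin{enumerate}
\item[(a)] $\norm{a_x\Phi'}_F+\norm{\nabla a_x\Phi'}_F\preceq1$, and hence
$\norm{(a_x-a_y)\Phi'}_F\preceq|x-y|$;
\item[(b)] $\norm{(1-F_x)F\Phi'}\preceq\eps^{3/2}$ and $\norm{(1-F_x)Fa_x\Phi'}\preceq\eps^{5/2}$;
\item[(c)] $\norm{R_xF\Phi'}+\norm{(\nabla_xR_x)Fa_x\Phi'}\preceq\eps^4$;
\item[(d)] $\norm{(a(g)F-Fa(g))\Phi'}\preceq\eps^{5/2}\norm g_{L^1}$ and
$\norm{(a^*(g)F-Fa^*(g))\Phi'}\preceq\eps^{3/2}(\norm g_{L^1}+\norm g_{L^2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u$ be the function on $\Lambda$ with $\hat u(\xi)=\chi(\xi/K)$. Then
$\norm{\partial^\beta u}_{L^1}\lesssim K^{|\beta|}$ and
$\norm{\partial^\beta u}_{L^2}\lesssim K^{|\beta|+3/2}$. On $\cF_K$ we have
$a_x=\int u(x-y)a_y\ud y$. Also $Fa_y=a_yF+(1-F_y)Fa_y$ by \eqref{eq.pull}. Hence, for every
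$\Phi'\in\cF_K$,
\begin{equation}\label{eq.ind1}
\norm{\partial^\beta a_x\Phi'}_F\le\norm{\partial^\beta u}_{L^2}\norm{\Phi'}_F
+\norm{\partial^\beta u}_{L^1}\sup_y\norm{(1-F_y)Fa_y\Phi'} .
\end{equation}
Since $(1-F_y)^2\le\int w(y-z)a_z^*a_z\ud z$ and $0\le F_z\le1$,
\begin{equation}\label{eq.ind2}
\norm{(1-F_y)Fa_y\Phi'}^2\le\int w(y-z)\norm{a_za_y\Phi'}_F^2\ud z .
\end{equation}
Put $S(\Phi')=\sup_x\norm{a_x\Phi'}_F$, which is finite. We claim that
$S(\Phi')\le2\norm u_{L^2}\norm{\Phi'}_F$, and argue by induction on the largest particle number in
$\Phi'$. The claim is trivial for the vacuum. Applying the induction hypothesis to $a_y\Phi'$ in
\eqref{eq.ind2}, we get from \eqref{eq.ind1} that
\[
S(\Phi')\le\norm u_{L^2}\norm{\Phi'}_F+2\norm u_{L^1}\norm u_{L^2}\norm w_{L^1}^{1/2}\,S(\Phi').
\]
The coefficient of $S(\Phi')$ on the right is $O((K^3\eps^3|\log\eps|)^{1/2})$, which is less than
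$\frac12$. This proves the claim. The bound for $\nabla a_x$ now follows from \eqref{eq.ind1} and
\eqref{eq.ind2}.

(b), (c) Let $\mathcal N_x$ be the number of particles within distance $1$ of $x$. By (a) and
\eqref{eq.pull}, $\norm{(\mathcal N_x+2)F\Phi''}\preceq\norm{\Phi''}_F$ for all $\Phi''\in\cF_K$. Let
$g(z,z')$ vanish unless $|z-x|,|z'-x|\le1$. Then
$|\sum_{i\ne j}g(x_i,x_j)|^2\le\mathcal N_x^2\sum_{i\ne j}|g(x_i,x_j)|^2$, and therefore
\[
\Big\lVert\sum_{i\ne j}g(x_i,x_j)F\Phi'\Big\rVert^2
\le\iint|g|^2\norm{(\mathcal N_x+2)Fa_za_{z'}\Phi'}^2
\preceq\iint|g(z,z')|^2\norm{a_za_{z'}\Phi'}_F^2 .
\]
In the same way $\norm{\sum_jg(x_j)F\Phi'}^2\preceq\int|g(z)|^2\norm{a_z\Phi'}_F^2$ for a function of
one variable. Because $a_x^2=0$, part (a) gives
\begin{equation}\label{eq.pauli}
\norm{a_za_x\Phi'}_F\preceq|z-x|,\qquad\norm{a_za_{z'}a_x\Phi'}_F\preceq|z-x||z'-x| .
\end{equation}
By \eqref{eq.bonf}, the squares of the four norms in (b) and (c) are thus $\preceq$
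\[
\int w^2,\qquad\int|z|^2w^2,\qquad\iint w(z)^2w(z')^2|z-z'|^2,\qquad
\int|z|^2|\nabla w|^2\int|z|^2w^2,
\]
respectively. By \eqref{eq.w} these are $O(\eps^3)$, $O(\eps^5)$, $O(\eps^8)$ and $O(\eps^8)$.

(d) By \eqref{eq.pull}, $a(g)F-Fa(g)=-\int\bar g(y)(1-F_y)Fa_y\ud y$, and (b) gives the first bound.
The second vector is $\int g(y)a_y^*\Theta_y\ud y$ with $\Theta_y=(1-F_y)F\Phi'$. By (a), (b) and
\eqref{eq.pull}, $\norm{\Theta_y}\preceq\eps^{3/2}$ and
$\norm{a_z\Theta_y}\preceq\eps^{3/2}+w(y-z)$. Now apply \eqref{eq.create}, Young's inequality and
\eqref{eq.w}.
\end{proof}

\subsection{The squares in the trial state (proof of Lemma \ref{lem.trial})}\label{sec.squares}

The operator $[t']$ is an even polynomial in the $d_\xi^*$, so it commutes with $t'_\xi$. Hence
\begin{equation}\label{eq.cc}
d_\xi\Phi=-t'_\xi\Phi .
\end{equation}
Let $\tau_x$ be either $L^{-3/2}\sum_{p\notin B}e^{ip\cdot x}t'_p$ or
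$L^{-3/2}\sum_{m\in B}e^{-im\cdot x}t'_m$. The restrictions on $p$ and $m$ are already built into
$t'$. Expand $t'$ in a Fourier series in the other three momenta on $[-K,K]^9$, and insert the factor
$\chi(3\xi/K)$ for each of them. This writes $\tau_x$ as a linear combination of products of three
operators $a(g)$ or $a^*(g)$. These preserve $\cF_K$ and have $\norm g_{L^1}+\norm g_{L^2}\preceq1$.
The absolute values of the coefficients have sum $\preceq\eps^3$.

By Lemma~\ref{lem.F}(d), each of the three factors is bounded in $\norm\cdot_F$ and commutes with $F$
up to an error $\preceq\eps^{3/2}$. Thus
\begin{equation}\label{eq.tau}
\norm{\tau_x\Phi}_F\preceq\eps^3,\qquad\norm{F\tau_x\Phi-\tau_x\Psi}\preceq\eps^{9/2}.
\end{equation}
Only $|\xi|\le K$ occurs in \eqref{eq.cc}, so Plancherel's theorem gives
\begin{equation}\label{eq.step1}
\sum_\xi e_\xi\norm{Fd_\xi\Phi+t'_\xi\Psi}^2\preceq\eps^9L^3 .
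\end{equation}
The argument for \eqref{eq.tau} also applies to the kernels $(1-\chi(p))p^\beta t'$. With
\eqref{eq.cc} it gives
\begin{equation}\label{eq.high}
\norm{\partial^\beta(a_x-\alpha_x)\Phi}_F\preceq\eps^3,\qquad|\beta|\le1 .
\end{equation}

\begin{lemma}\label{lem.local}
Let $(\Phi',\Psi')$ be $(\Phi,\Psi)$ or $(\partial a_x\Phi,\partial\alpha_x\Psi)$, where $\partial$
is a first derivative in $x$. For $l\le3$,
\[
\norm{a_{z_1}\cdots a_{z_l}F\Phi'-\alpha_{z_1}\cdots\alpha_{z_l}\Psi'}
\preceq\eps^{5/2}+\sum_{i<j}|z_i-z_j|\,w(z_i-z_j)\lesssim\eps .
\]
\end{lemma}

\begin{proof}
By \eqref{eq.pull}, the first vector equals
$\prod_{i<j}(1-w(z_i-z_j))\prod_iF_{z_i}\cdot Fa_{z_1}\cdots a_{z_l}\Phi'$. By \eqref{eq.pauli} and
Lemma~\ref{lem.F}(b), replacing the two products by $1$ causes the stated error. All the operators
$a$ and $\alpha$ anticommute and are bounded in $\norm\cdot_F$. So \eqref{eq.high} lets us replace
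each $a$, including $\partial a_x$, by $\alpha$, with an error $\preceq\eps^3$. Finally, move $F$ to
the right by Lemma~\ref{lem.F}(d).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.trial}]
We shall use the following consequence of \eqref{eq.create} and \eqref{eq.w}. If
$|g(y)|\lesssim\varrho(x-y)$, then
\begin{equation}\label{eq.create2}
\sup_y\norm{\Theta_y}\preceq\eps^{5/2}\ \text{ and }\ \sup_{y,z}\norm{a_z\Theta_y}\preceq\eps
\quad\Longrightarrow\quad\Big\lVert\int g(y)a_y^*\Theta_y\ud y\Big\rVert\preceq\eps^4 .
\end{equation}
Define $\Xi_{xy}=a_yFa_x\Phi-\alpha_y\alpha_x\Psi$. This is smooth in $x$ and vanishes at $x=y$. We
have
\[
a_z\nabla_x\Xi_{xy}=\big(a_za_yF\nabla a_x\Phi-\alpha_z\alpha_y\nabla\alpha_x\Psi\big)
-\alpha_y\nabla\alpha_x(a_z-\alpha_z)\Psi .
\]
Lemma~\ref{lem.local} and integration in $x$ therefore give
\begin{equation}\label{eq.Xi}
\norm{\nabla_x\Xi_{xy}}+\frac{\norm{\Xi_{xy}}}{|x-y|}\preceq\eps^{5/2},\qquad
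\norm{a_z\nabla_x\Xi_{xy}}+\frac{\norm{a_z\Xi_{xy}}}{|x-y|}\preceq\eps .
\end{equation}

\emph{The potential square.} If $x-y$ lies in the support of $v$, then \eqref{eq.pull} gives
\[
(a_ya_x-f(x-y)\alpha_y\alpha_x)\Psi=f(x-y)\big(\Xi_{xy}-(1-F_x)F_yFa_ya_x\Phi\big).
\]
Write $a_ya_x=-a_x(a_y-a_x)$. By \eqref{eq.Xi} and Lemma~\ref{lem.F}(a),(b), the norm of this vector
is $\preceq\eps^{5/2}|x-y|f(x-y)$. Since $\int|x|^2vf^2\le24\pi\eps^3$, we get
$\ev\cV_\Psi\preceq\eps^8L^3$.

By \eqref{eq.step1} it remains to show that
\begin{equation}\label{eq.goal}
\sum_\xi e_\xi\norm{(d_\xi+\varphi_\xi)\Psi-Fd_\xi\Phi}^2\preceq\eps^8L^3 .
\end{equation}
Recall that $\varphi_\xi$ is the commutator of $d_\xi$ with
$[\varphi]=\frac12\iint w(x-y)a_x^*a_y^*\alpha_y\alpha_x$, and that
$1-F_x=\int w(x-y)a_y^*a_y\ud y-R_x$.

\emph{Momenta outside $B$.} For $p\notin B$ the vector in \eqref{eq.goal} is
$L^{-3/2}\int e^{-ip\cdot x}U_x\ud x$, where
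\[
U_x=a_x\Psi+\int w(x-y)a_y^*\alpha_y\alpha_x\Psi\ud y-Fa_x\Phi
=-\int w(x-y)a_y^*\Xi_{xy}\ud y+R_xFa_x\Phi .
\]
Since $e_p\le p^2$, these momenta contribute at most $\int\norm{\nabla U_x}^2\ud x$. The gradient
consists of four terms. The two involving $\Xi$ are $\preceq\eps^4$ by \eqref{eq.Xi} and
\eqref{eq.create2}, used with $g=|x-y|\nabla w(x-y)$ and with $g=w(x-y)$. The two involving $R_x$ are
$\preceq\eps^4$ by Lemma~\ref{lem.F}(a),(c).

\emph{Momenta in $B$.} For $m\in B$ the vector in \eqref{eq.goal} is
$L^{-3/2}\int e^{im\cdot x}a_x^*V_x\ud x$, where
\[
V_x=(1-F_x)\Psi-\int w(x-y)a_y^*\alpha_y\Psi\ud y
=\int w(x-y)a_y^*(a_y-\alpha_y)\Psi\ud y-R_x\Psi .
\]
By Lemma~\ref{lem.local}, \eqref{eq.create2} and Lemma~\ref{lem.F}(c), $\norm{V_x}\preceq\eps^4$.
Next, \eqref{eq.pull} gives
\[
a_zV_x=w(x-z)(F_xa_z-\alpha_z)\Psi+\int w(x-y)a_y^*(a_y-\alpha_y)a_z\Psi\ud y-R_xa_z\Psi .
\]
We bound the three terms in turn. Write $a_z=a_x+(a_z-a_x)$ in $(1-F_x)Fa_z\Phi$. By
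Lemmas~\ref{lem.F}(a),(b) and~\ref{lem.local}, the first term has norm
$\preceq w(x-z)(\eps^{5/2}+\eps^{3/2}|x-z|)$. By Lemma~\ref{lem.local} and \eqref{eq.create}, the
second has squared norm
\[
\preceq\eps^8+\int w(x-y)^2|y-z|^2w(y-z)^2\ud y .
\]
The third has norm at most $\norm{R_xFa_z\Phi}\preceq\eps^4$. By \eqref{eq.w} we conclude that
\[
\norm{a_zV_x}^2\preceq\eps^8+b(x-z)\qquad\text{for a function $b\ge0$ with }\int b\lesssim\eps^8 .
\]
Let $\check\chi$ be the function on $\Lambda$ with Fourier transform $\chi$. Its $L^1$ and $L^2$
norms are $O(1)$. We have $e_m\le\chi(m)^2$ on $B$. By Plancherel's theorem and \eqref{eq.create},
the momenta in $B$ contribute at most
\[
\int\Big\lVert\int\check\chi(x-y)a_x^*V_x\ud x\Big\rVert^2\ud y
\preceq L^3\Big(\eps^8\norm{\check\chi}_{L^2}^2+\eps^8\norm{\check\chi}_{L^1}^2
+\norm b_{L^1}\norm{\check\chi}_{L^2}^2\Big)\lesssim\eps^8L^3 .
\]
This proves \eqref{eq.goal}.
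\end{proof}

\appendix

\section{The constant term (proof of Lemma \ref{lem.const})}\label{app.const}

By \eqref{eq.HV} and \eqref{eq.vac},
\[
E_*=E_F+\frac1{2L^3}\sum_{m,n\in B}(\mu+\mu\omega)^\as(k,k)-\frac1{4L^6}\sum_{p,q,m,n}D|X^+|^2 .
\]
After division by $L^3$ these are Riemann sums. By Lemma~\ref{lem.kernels}, the summands are
piecewise smooth and integrably decaying, with bounds that depend only on $\eps$ and $R_*$. For large
$L$ we may therefore replace the sums by integrals, with an error $O(\eps^7)$.

Next we remove the term $\eps^5$ from the denominator of $t$. This changes $D|X^+|^2$ by
$O(\eps^{11}D^{-2})$ on a bounded set. There $D\ge e_q+e_m+e_n$, so $D^{-2}$ is integrable. With
$\BB$ the unit ball of $\R^3$, we obtain
\[
\frac{E_*}{L^3}=\frac35\rho+\frac1{2(2\pi)^6}\iint_{\BB^2}\Big[(\mu+\mu\omega)^\as(k,k)
-\frac1{4(2\pi)^3}\int_{p,q\notin\BB}\frac{\mu^\as(r,k)^2}{r^2-k^2}\ud r\Big]\ud m\ud n+O(\eps^7),
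\]
where $p=P+r$ and $q=P-r$. We write the bracket as $\mathcal G_0+\mathcal G_1$, with
\begin{align*}
\mathcal G_0&=(\mu+\mu\omega)^\as(k,k)
-\frac1{4(2\pi)^3}\PV\!\int_{\R^3}\frac{\mu^\as(r,k)^2}{r^2-k^2}\ud r,\\
\mathcal G_1&=\frac1{4(2\pi)^3}\PV\!\int\big(\one_\BB(p)+\one_\BB(q)-\one_\BB(p)\one_\BB(q)\big)
\frac{\mu^\as(r,k)^2}{r^2-k^2}\ud r .
\end{align*}
Here $\PV$ is the limit $\delta\to0$ of the integral restricted to
\begin{equation}\label{eq.cut}
|r^2-k^2|>\delta(r^2+k^2).
\end{equation}
It agrees with the usual principal value in the variable $|r|$. The cutoff \eqref{eq.cut} is
convenient because it is scale invariant and symmetric in $r$ and $k$.

\subsection{Scattering in vacuum}

The multiplier $\PV(r^2-k^2)^{-1}$ has the convolution kernel $\cos(|k||x|)/(4\pi|x|)$. Thus
\[
\mathcal G_0=2\int\mu(1+\omega)\sin^2(k\cdot x)
-\iint\mu(x)\mu(y)\sin(k\cdot x)\sin(k\cdot y)\frac{\cos(|k||x-y|)}{4\pi|x-y|}.
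\]
Expand to fourth order in $k$. By \eqref{eq.newton} the remainder is $O(\eps^7)$. To evaluate the
terms we use $(-\Delta)^{-1}(x\mu)=2x\omega$. We also use that $\Delta^{-2}$ has the kernel
$-|x-y|/(8\pi)$ on functions of mean zero. With \eqref{eq.moments} the result is
\begin{align*}
\mathcal G_0&=2\int\mu\,(k\cdot x)^2-\frac23\int\mu\,(k\cdot x)^4-4k^2\int\omega^2(k\cdot x)^2
+O(\eps^7)\\
&=16\pi\eps^3|k|^2-\frac{48\pi}5\eps^3\eps_0^2|k|^4+O(\eps^7).
\end{align*}
The averages of $|k|^2$ and $|k|^4$ over $m,n\in\BB$ are $3/10$ and $9/70$. Hence
\begin{equation}\label{eq.G0}
\frac1{2(2\pi)^6}\iint_{\BB^2}\mathcal G_0
=\rho\Big[\frac2{5\pi}\eps^3-\frac{18}{175\pi}\eps^3\eps_0^2\Big]+O(\eps^7).
\end{equation}

\subsection{The Pauli-blocked region}

Fix $P$ and the direction of $r$. Each indicator function in $\mathcal G_1$ then restricts $|r|$ to
an interval $[0,s_0]$ with $s_0\le2$. For $g\in C^1$, subtracting the value of $s^2g(s)/(s+|k|)$ at
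$s=|k|$ shows that
\begin{equation}\label{eq.PV}
\Big|\int_0^{s_0}\one_{|s^2-k^2|>\delta(s^2+k^2)}\frac{s^2g(s)}{s^2-k^2}\ud s\Big|
\lesssim\norm g_{C^1}\big(1+\big|\log|s_0-|k||\big|\big),
\end{equation}
uniformly in $\delta\le\frac12$. The right side is integrable in $k$. So the limit $\delta\to0$ can
be taken outside the integral over $m$ and $n$. By Lemma~\ref{lem.kernels}, we may also replace
$\mu^\as$ by $16\pi\eps^3r\cdot k$, with an error $O(\eps^8)$.

The term with $\one_\BB(p)\one_\BB(q)$ is odd under $r\leftrightarrow k$ and integrates to zero. The
other two terms are equal. This gives
\begin{equation}\label{eq.G1}
\frac1{2(2\pi)^6}\iint_{\BB^2}\mathcal G_1=\frac{\eps^6}{128\pi^7}\,\mathcal I+O(\eps^8),\qquad
\mathcal I=\PV\!\iiint_{\BB^3}J\ud p\ud m\ud n,
\end{equation}
where
\[
J=\frac{16(r\cdot k)^2}{r^2-k^2}=\frac{(|m-p|^2-|n-p|^2)^2}{(m-p)\cdot(n-p)} .
\]

We reduce $\mathcal I$ by Crofton's scaling argument from geometric probability. With the cutoff
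\eqref{eq.cut} included, $J$ is locally bounded, translation invariant and homogeneous of degree $2$.
Dilate the three points about the origin until one of them, $x$, reaches the unit sphere. This gives a
factor $\int_0^1s^{10}\ud s=1/11$. Then dilate about $x$ until a second point $x'$ reaches the sphere.
This gives a factor $\int_0^1s^7\ud s=1/8$ and the Jacobian $(x'-x)\cdot x'=|x-x'|^2/2$.

Put $|x-x'|=2c$. The distribution of $c$ under the surface measure on $S^2\times S^2$ is
$32\pi^2c\ud c$. Summing over the ordered choices of $x,x'$ among $p,m,n$, we get
\begin{equation}\label{eq.crofton}
88\,\mathcal I=128\pi^2\int_0^1c^3\big(A_1(c)+2A_2(c)\big)\ud c .
\end{equation}
Here $A_1=\int_\BB J\ud p$ with $m,n\in S^2$ at distance $2c$, and $A_2=\int_\BB J\ud n$ with
$p,m\in S^2$ at distance $2c$.

We may let $\delta\to0$ inside \eqref{eq.crofton}. For $A_1$ this follows from \eqref{eq.PV}. For
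$A_2$, the cutoff is symmetric under reflection of $n$ in the plane $(m-p)\cdot(n-p)=0$. The integral
along each chord parallel to $m-p$ is therefore at most $Cc^{-1}(1+|\log d|)$, where $d$ is the
distance from that plane to the nearer endpoint. This bound is integrable as well. In both cases the
limit is an ordinary one-dimensional principal value.

Write $b=\sqrt{1-c^2}$ and $\ell=\log\frac{1+c}{1-c}$.

\emph{Calculation of $A_1$.} Here $|k|=c$, $|P|=b$ and $k\perp P$. Let $s=|r|$, and let $u$ be the
cosine of the angle between $r$ and $P$. The condition $p\in\BB$ reads $u\le u_0:=(c^2-s^2)/(2bs)$.
The azimuthal average of $(r\cdot k)^2$ is $c^2s^2(1-u^2)/2$. Therefore
\begin{align*}
A_1&=16\pi c^2\Big[\frac43\int_0^{1-b}\frac{s^4\ud s}{s^2-c^2}
+\PV\!\int_{1-b}^{1+b}\Big(\frac23+u_0-\frac{u_0^3}3\Big)\frac{s^4\ud s}{s^2-c^2}\Big]\\
&=16\pi c^2\Big[\frac23\Big(\frac83-\frac{c^3\ell}2\Big)-(1+b^2)+\frac{1+3b^2}9\Big]
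=16\pi c^2\Big[\frac29+\frac23c^2-\frac13c^3\ell\Big].
\end{align*}

\emph{Calculation of $A_2$.} Take $p=(b,0,-c)$, $m=(b,0,c)$ and $n=(n_\perp,z)$. Then
$(m-p)\cdot(n-p)=2c(z+c)$. Put $Y=1-z^2$ and $T=2+2cz-4c^2$, so that
\[
|n-p|^2-|m-p|^2=|n_\perp|^2-Y+T-2bn^1 ,
\]
where $n^1$ is the first component of $n$. Integrate the square of this over the disc
$|n_\perp|^2\le Y$, and then divide the resulting polynomial by $z+c$. We find
\begin{align*}
A_2&=\frac\pi{2c}\PV\!\int_{-1}^1\frac{Y\big(\frac13Y^2-TY+T^2+b^2Y\big)}{z+c}\ud z\\
&=\frac\pi{2c}\Big[\frac\ell3\big(10-66c^2+150c^4-94c^6\big)
+\frac{44}3c-\frac{520}9c^3+\frac{188}3c^5\Big].
\end{align*}

Finally, $\int_0^1c^{2j}\ell\ud c=\frac1{2j+1}\big(2\log2+\sum_{i=1}^j\frac1i\big)$. Hence
\[
\int_0^1c^3A_1\ud c=\pi\Big(\frac{56}{81}-\frac{32}{27}\log2\Big),\qquad
\int_0^12c^3A_2\ud c=\pi\Big(\frac{6304}{2835}+\frac{704}{945}\log2\Big).
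\]
The sum is $8\pi(1033-156\log2)/2835$. By \eqref{eq.crofton},
$\mathcal I=128\pi^3(1033-156\log2)/31185$, and so
\[
\frac{\mathcal I}{128\pi^7}=\frac1{6\pi^2}\cdot\frac{2066-312\log2}{10395\pi^2}.
\]
Together with \eqref{eq.G0} and \eqref{eq.G1}, this proves Lemma~\ref{lem.const}.\qed

\begin{thebibliography}{BBCOS26b}

\bibitem[BBCOS26a]{BBCOS26a} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati and B.~Schlein.
The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound. arXiv:2603.13084.

\bibitem[BBCOS26b]{BBCOS26b} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati and B.~Schlein.
Lee--Huang--Yang energy for dilute Bose gases: an upper bound for general potentials.
arXiv:2609.25314.

\bibitem[Bro25]{Bro25} M.~Brooks. Diagonalizing Bose gases in the Gross--Pitaevskii regime and
beyond. \emph{Commun. Math. Phys.} \textbf{406} (2025).

\bibitem[CHN24]{CHN24} M.~R.~Christiansen, C.~Hainzl and P.~T.~Nam. The correlation energy of the
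electron gas in the mean-field regime. arXiv:2405.01386.

\bibitem[CK60]{CK60} F.~Coester and H.~K\"ummel. Short-range correlations in nuclear wave functions.
\emph{Nucl. Phys.} \textbf{17} (1960), 477--485.

\bibitem[DZ19]{DZ19} S.~Ding and S.~Zhang. Fermi-liquid description of a single-component Fermi gas
with $p$-wave interactions. \emph{Phys. Rev. Lett.} \textbf{123} (2019), 070404.

\bibitem[FGHP21]{FGHP21} M.~Falconi, E.~L.~Giacomelli, C.~Hainzl and M.~Porta. The dilute Fermi gas
via Bogoliubov theory. \emph{Ann. Henri Poincar\'e} \textbf{22} (2021), 2283--2353.

\bibitem[FS20]{FS20} S.~Fournais and J.~P.~Solovej. The energy of dilute Bose gases.
\emph{Ann. of Math.} \textbf{192} (2020), 893--976.

\bibitem[FS23]{FS23} S.~Fournais and J.~P.~Solovej. The energy of dilute Bose gases II: the general
case. \emph{Invent. Math.} \textbf{232} (2023), 863--994.

\bibitem[GHNS25]{GHNS25} E.~L.~Giacomelli, C.~Hainzl, P.~T.~Nam and R.~Seiringer. The Huang--Yang
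conjecture for the low-density Fermi gas. arXiv:2505.22340.

\bibitem[GHNS26]{GHNS26} E.~L.~Giacomelli, C.~Hainzl, P.~T.~Nam and R.~Seiringer. The Huang--Yang
formula for the low-density Fermi gas: upper bound. \emph{Comm. Pure Appl. Math.} (2026),
doi:10.1002/cpa.70040.

\bibitem[HSS26]{HSS26} C.~Hainzl, F.~Saxler and R.~Seiringer. The Huang--Yang formula for a
two-dimensional Fermi gas: upper bound. arXiv:2606.03356.

\bibitem[Has22]{Has22} M.~B.~Hastings. Perturbation theory and the sum of squares. arXiv:2205.12325.

\bibitem[Jas55]{Jas55} R.~Jastrow. Many-body problem with strong forces. \emph{Phys. Rev.}
\textbf{98} (1955), 1479--1484.

\bibitem[Kai12]{Kai12} N.~Kaiser. Resummation of in-medium ladder diagrams: $s$-wave effective range
and $p$-wave interaction. arXiv:1210.0783.

\bibitem[LS24a]{LS24a} A.~B.~Lauritsen and R.~Seiringer. Ground state energy of the dilute
spin-polarized Fermi gas: Upper bound via cluster expansion. \emph{J. Funct. Anal.} \textbf{286}
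(2024), 110320. arXiv:2301.04894.

\bibitem[LS24b]{LS24b} A.~B.~Lauritsen and R.~Seiringer. Ground state energy of the dilute
spin-polarized Fermi gas: Lower bound. arXiv:2402.17558.

\bibitem[LSS05]{LSS05} E.~H.~Lieb, R.~Seiringer and J.~P.~Solovej. Ground-state energy of the
low-density Fermi gas. \emph{Phys. Rev. A} \textbf{71} (2005), 053605.

\bibitem[LY01]{LY01} E.~H.~Lieb and J.~Yngvason. The ground state energy of a dilute two-dimensional
Bose gas. \emph{J. Stat. Phys.} \textbf{103} (2001), 509--526.

\bibitem[Rob71]{Rob71} D.~W.~Robinson. \emph{The Thermodynamic Pressure in Quantum Statistical
Mechanics}. Lecture Notes in Physics \textbf{9}, Springer, 1971.

\bibitem[YY09]{YY09} H.-T.~Yau and J.~Yin. The second order upper bound for the ground energy of a
Bose gas. \emph{J. Stat. Phys.} \textbf{136} (2009), 453--503.

\end{thebibliography}
\end{document}
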